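\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\kk}{\mathbf{k}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title{On the specialization of Thue and index form equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}
A \emph{parametrized Thue equation} is an equation
\begin{equation}\label{eq:thue}
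F(t;x,y)=m,
\end{equation}
where $m$ is a non-zero integer and $F$ is a binary form, with at least three
distinct linear factors, whose coefficients are integer polynomials in
$t=(t_1,\dotsc,t_r)$. A solution in polynomials of $t$ supplies solutions for
many $t$ at once. Let us call every other integer solution \emph{sporadic}.

The central problem on such equations, since the work of Thomas \cite{Th}, has
been to show that sporadic solutions are rare. They need not be finite in
number. The only polynomial solution of $x^3-ty^3=1$ is $(1,0)$, and yet
$(u,1)$ is a solution for $t=u^3-1$. What one can hope for in general is that
they occur only for a set of parameters of density zero. This would imply that
(\ref{eq:thue}) has a polynomial solution as soon as it is soluble for every
$t$, which is a case of a problem of Schinzel \cite{Sch}. The same questions
arise for decomposable forms in more variables, and notably for index forms,
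whose solutions are the power integral bases of a number field.

To our knowledge, the following is what has been available.

\begin{center}\begin{tabular}{l|l}
family & sporadic solutions\\ \hline
special pencils with generic units & none for large $t$\\
all binary forms of given degree & none for a positive proportion\\
$x^2-ty^2=1$ & none of size $t^{O(1)}$ for almost all $t$\\
index forms & boundedly many for each $t$
\end{tabular}\end{center}

References are given in section \ref{sec:past}. We solve the problem for
\emph{every} parametrized Thue equation, in any number of parameters. The
proportion of $t$ of size at most $T$ for which (\ref{eq:thue}) has a sporadic
solution, of any size, is $O(T^{-\delta})$ for some $\delta>0$ (Theorem
\ref{thm:thue}). Schinzel's problem thus has a positive answer for
(\ref{eq:thue}). The same bound holds for every decomposable form that is
triangularly connected and irreducible over $\Qbar(t)$ (Theorem
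\ref{thm:main}).

As a consequence, we determine how many power integral bases the number field
defined by a random polynomial $f$ of degree $d\geq 3$ has (Theorem
\ref{thm:mono} and Corollary \ref{cor:density}). Order polynomials by height,
and identify a generator $\gamma$ with $\pm\gamma+v$, $v\in\Z$. The proportions
are then as follows, with
\[\varpi_d=\zeta\bigl(\tfrac{d(d+1)}{2}-1\bigr)\big/\zeta(2),\qquad
\varpi_3=0.6303\dotsc,\quad \varpi_4=0.6091\dotsc\]

\begin{center}\begin{tabular}{l|ccc}
& no basis & exactly one & two or more\\ \hline
$f$ arbitrary & $1$ & $0$ & $0$\\
$f$ monic & $1-\varpi_d$ & $\varpi_d$ & $0$
\end{tabular}\end{center}

For a single $t$, linear forms in logarithms bound the solutions only by
$\exp(T^{C})$. We gain by comparing solutions that belong to different
parameters in one small cube. The number fields attached to these parameters are
unrelated, but the linear factors of $F$ vary holomorphically on a much larger
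polydisc. In section \ref{sec:small} we interpolate solutions of size
$T^{O(1)}$ by polynomials, and we use ramification to show that the
interpolating vector is essentially unique. In section \ref{sec:large} we treat
all larger solutions by one auxiliary function, which has to vanish to high
order at every parameter carrying such a solution. No hypothesis on units or
regulators is made.

\section{Notation}\label{sec:not}
We fix positive integers $w_1,\dotsc,w_r$ and let
\[\cB(T)=\{t\in\Z^r: |t_i|\leq T^{w_i}\text{ for all }i\}.\]
We always take $T$ to be large. A statement holds for \emph{almost all} $t$ if,
for some $\delta>0$, it fails for only $O(T^{-\delta}\#\cB(T))$ elements of
$\cB(T)$. We write $|x|$ for the maximum norm of a vector, $|\alpha|$ for the
sum of the entries of a multi-index, $\|P\|$ for the largest modulus of a
coefficient of a polynomial $P$, and $D(\varrho)$ for the polydisc
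$\{s\in\C^r:|s|\leq\varrho\}$. By Gelfond's inequality (\cite{BG}, \S1.6),
$\|P_1\|\ll\|P_1P_2\|$ for non-zero integer polynomials of bounded degree. The
letter $C$ stands for positive constants, not always the same.

A \emph{decomposable form} is a non-zero $F\in\Z[t][x_1,\dotsc,x_k]$,
$k\geq 2$, that factors over the algebraic closure of $\Q(t)$ into $n$ linear
forms in $x$ with no common zero other than $0$. A \emph{triangle} is a set of
three linear factors that are linearly dependent and pairwise
non-proportional. Join two factors if they are proportional or lie in a common
triangle. We say that $F$ is (triangularly) \emph{connected} if the resulting
graph is connected; the notion is due to Gy\H{o}ry and Papp \cite{GP}. We say
that $F$ is \emph{non-split} if it is irreducible over $\Qbar(t)$, or if $k=2$
and $F$ is not a product of linear forms over $\Qbar(t)$.

A \emph{polynomial solution} is a vector $P\in\Q[t]^k$ such that $F(t;P(t))$ is
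a non-zero constant. A pair $(t,x)\in\Z^r\times\Z^k$ with $F(t;x)\neq0$ is
\emph{sporadic} if $x$ is not the value at $t$ of any polynomial solution.

Given $F$, we fix a field $K=\Q(t)(z)$ over which it splits, where the minimal
polynomial $\Phi\in\Z[t][Z]$ of $z$ is monic of degree $N$. Let $R=\Z[t][z]$,
and let $\Nm:R\to\Z[t]$ be the norm. The \emph{degree} of an element of $R$ is
the largest degree of its coordinates in the basis $1,z,\dotsc,z^{N-1}$. We
write
\[qF=\ell_1\dotsm\ell_n,\qquad \Delta=q\Disc\Phi,\]
where $0\neq q\in\Z[t]$ and the $\ell_j$ are linear forms over $R$. If
$t\in\Z^r$ and $\Delta(t)\neq0$, evaluation at $t$ extends to $N$ homomorphisms
$\sigma$ from $R$ to the algebraic integers in $\C$. They are permuted by
$\mathrm{Gal}(\Qbar/\Q)$, and $\prod_\sigma\sigma(y)=(\Nm y)(t)$.

Let $L=\lfloor T^\kappa\rfloor$, where $0<\kappa\leq1/7$ is to be chosen. A
\emph{cube} is a set $\tau+\{0,\dotsc,L-1\}^r$, $\tau\in L\Z^r$, that meets
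$\cB(T)$. There are $O(L^{-r}\#\cB(T))$ cubes. Inside a cube we write
$t=\tau+s$. Let $\deg_w$ be the degree for which $t_i$ has weight $w_i$. The
cube is \emph{good} if $|\Delta(\tau)|\geq T^{\deg_w\Delta-1/2}$.

\begin{lem}\label{lem:good}
Almost all $t$ lie in good cubes. If the cube at $\tau$ is good and
$B\in\Z[t]$ is a non-constant divisor of $\Delta$, then
$|B(\tau+s)|\asymp|B(\tau)|\gg T^{1/2}$ for $s\in D(T^{1/3})$.
\end{lem}
\begin{proof}
For a fixed polynomial $B$ and $|s|\leq T$,
\[B(\tau)\ll T^{\deg_wB},\qquad B(\tau+s)-B(\tau)\ll |s|\,T^{\deg_wB-1}.\]
If the cube is good, the first bound, applied to $\Delta/B$, gives
$|B(\tau)|\gg T^{\deg_wB-1/2}$, and the second assertion follows. If it is not
good, then $|\Delta|\leq2T^{\deg_w\Delta-1/2}$ on $\tau+[0,L)^r$. Now apply
Lemma \ref{lem:sublevel} to the polynomial
$T^{-\deg_w\Delta}\Delta(T^{w_1}u_1,\dotsc,T^{w_r}u_r)$.
\end{proof}

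Thus, for a good cube, the roots of $\Phi(\tau+s,Z)$ form $N$ holomorphic
branches on $D(T^{1/3})$. At each point of the cube they give the $N$
homomorphisms $\sigma$, and we use the same letter for a branch. Every $y\in R$
gives holomorphic functions $y^\sigma(s)$, bounded by $T^C$ if $y$ is fixed.
If $g$ is holomorphic and $|g|\leq Y$ on $D(T^{1/3})$, then, by Cauchy's
inequalities, its Taylor coefficients $g_\alpha$ at $0$ satisfy
\begin{equation}\label{eq:taylor}
\sum_\alpha|g_\alpha|\leq2^rY,\qquad
\Bigl|g(s)-\sum_{|\alpha|\leq b}g_\alpha s^\alpha\Bigr|\leq YT^{-b/7}
\quad\text{on }D(2L)
\end{equation}
for every integer $b\geq0$.

\section{Solutions of polynomial size}\label{sec:small}
\subsection{Classes of solutions}
In this section, $F$ is a non-split decomposable form and $A>0$ is given. Let
$\eta=1/(10n^2)$. We shall choose integers $b$ and $a$, and then $\kappa$, in
this order and in terms of $F$, $A$ and the weights only. Implied constants may
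depend on all of these, but the exponents $C$ do not depend on $a$, $b$ or
$\kappa$. We let $\delta=\kappa/4$, and we will have $\delta\leq\eta$.

Fix a good cube and one branch, by means of which we view the elements of $K$
as meromorphic functions. By a \emph{solution} we mean a pair $(t,x)$ with $t$
in the cube, $x\in\Z^k$, $|x|\leq T^A$ and $0<|F(t;x)|\leq T^\delta$. The
numbers $|\ell_j(t;x)|$ are at most $T^C$. Their product is a positive integer,
so they are also at least $T^{-C}$. We divide the solutions into
$O(T^\delta(\log T)^n)$ \emph{classes} according to the value $m=F(t;x)$ and to
the powers of two $U_j$ such that $U_j\leq|\ell_j(t;x)|<2U_j$. By Lemma
\ref{lem:good}, a non-empty class has
\begin{equation}\label{eq:prodU}
U_1\dotsm U_n\ll|q(\tau)|\,T^\delta .
\end{equation}

Fix such a class. We call $G\in\Z[s]^k$ \emph{admissible} if it has degree at
most $a$, $\|G\|\leq T^{A+1}$, the polynomial $F(\tau+s;G(s))$ is non-zero, and
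\begin{equation}\label{eq:adm}
|\ell_j(\tau+s;G(s))|\leq T^\eta U_j\qquad
\text{for all $j$ and all $s\in D(1)$.}
\end{equation}

\subsection{Interpolation}
Write $M=\binom{a+r}{r}$.

\begin{lem}\label{lem:interp}
One can choose $b$, $a$ and $\kappa$ so that the following holds. Let
$(\tau+s^{(i)},x^{(i)})$, $1\leq i\leq M$, be solutions in the class, and
suppose that no non-zero polynomial of degree at most $a$ vanishes at all the
$s^{(i)}$. Then there are an admissible $G$ and integers $c_i$, not all zero,
such that $G(s^{(i)})=c_ix^{(i)}$ for every $i$.
\end{lem}
\begin{proof}
Let $V\neq0$ be the determinant of the values at the $s^{(i)}$ of the monomials
of degree at most $a$. By Cramer's rule, there are $\Lambda_i\in\Z[s]$ of
degree at most $a$ with $\Lambda_i(s^{(i)})=V$, $\Lambda_i(s^{(i')})=0$ for
$i'\neq i$, and $\|\Lambda_i\|\ll L^{aM}$. We take $\kappa=\eta/(4aM)$, so that
$L^{aM}\leq T^{\eta/4}$. We look for
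\[G=\sum_{i=1}^M e_i\Lambda_i\,x^{(i)},\qquad e_i\in\Z,\]
of degree at most $a-b$. This imposes $E=k\bigl(M-\binom{a-b+r}{r}\bigr)$
linear equations on the $e_i$, with coefficients $O(T^{A+\eta/4})$. For fixed
$b$ we have $E/M\to0$ as $a\to\infty$. We can therefore choose $a>b$ with $E<M$
and $(A+1)E/(M-E)\leq\eta/2$. Siegel's lemma (\cite{BG}, Lemma 2.9.1) gives a
non-zero solution with $|e_i|\leq T^{\eta/2}$.

We have $G(s^{(i)})=c_ix^{(i)}$ with $c_i=Ve_i$, and so $F(\tau+s;G(s))$ is not
identically zero. Moreover $\|G\|\leq T^{A+1}$, and $|G(s)|\leq T^{A+1}$ on
$D(2L)$.

It remains to check (\ref{eq:adm}). In $\ell_j(\tau+s;G(s))$, replace each
coefficient of $\ell_j$ by its Taylor polynomial of degree $b$. The result is a
polynomial $p_j(s)$ of degree at most $a$. By (\ref{eq:taylor}),
\[|p_j(s)-\ell_j(\tau+s;G(s))|\leq T^{C+A+1-b/7}\leq U_j\qquad\text{on }D(2L),\]
provided that $b$ is large enough. Since $U_j\geq T^{-C}$, this choice of $b$
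does not depend on $a$. Hence $p_j(s^{(i)})\ll|V|T^{\eta/2}U_j$. As
$p_j=V^{-1}\sum_ip_j(s^{(i)})\Lambda_i$, we get $p_j(s)\ll T^{3\eta/4}U_j$ on
$D(1)$, and (\ref{eq:adm}) follows.
\end{proof}

\subsection{Ramification and uniqueness}
\begin{lem}\label{lem:unique}
Any two admissible vectors $G$, $G'$ for the same class are proportional over
$\Q(s)$.
\end{lem}
\begin{proof}
Consider
\[\Psi(s,X)=F(\tau+s;XG(s)-G'(s))\in\Z[s,X].\]
It has degree $n$ in $X$, and its roots are the elements
$\rho_j=\ell_j(G')/\ell_j(G)$ of $K$. By (\ref{eq:prodU}), (\ref{eq:adm}) and
Lemma \ref{lem:good},
\[|\Psi(s,X)|\leq\frac{\prod_j2T^\eta U_j}{|q(\tau+s)|}\ll T^{(n+1)\eta}
\qquad\text{for }s\in D(1),\ |X|\leq1 .\]
Hence $\|\Psi\|\ll T^{(n+1)\eta}$.

We claim that every $\rho_j$ lies in $\Qbar(t)$. Suppose that $\rho=\rho_j$
does not. Being algebraic over $\Q(t)$, it does not lie in $\C(t)$ either. Let
$\Psi_0\in\Z[s,X]$ be an irreducible factor of $\Psi$ having $\rho$ as a root,
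and let $\Theta\in\Z[s]$ be its discriminant with respect to $X$. Then
$\Theta\neq0$ and, by Gelfond's inequality,
\[\|\Theta\|\ll T^{(2n-2)(n+1)\eta}\leq T^{1/5}.\]
Since $\C^r$ is simply connected, the purity of the branch locus shows that the
non-trivial extension $\C(t)(\rho)/\C(t)$ is ramified along some irreducible
hypersurface of $\C^r$. The polynomial $\Theta(t-\tau)$ vanishes on this
hypersurface. So does $\Disc\Phi$, because $\rho\in K$. These two integer
polynomials therefore have a non-constant common factor $B\in\Z[t]$. Then
\[|B(\tau)|\leq\|B(\tau+s)\|\ll\|\Theta\|\ll T^{1/5},\]
contrary to Lemma \ref{lem:good}. The claim is proved.

If $F$ is irreducible over $\Qbar(t)$, its linear factors are conjugate over
$\Qbar(t)$ up to scalars. The $\rho_j$ are then conjugate, and hence all equal
to some $\rho$. Every $\ell_j$ vanishes at $G'-\rho G$, and so $G'=\rho G$.
Suppose instead that $k=2$. If $G$ and $G'$ were independent, each form
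$\ell_j/\ell_j(G)$ would have coefficients in $\Qbar(t)$, since it takes the
values $1$ and $\rho_j$ on a basis of $\Q(t)^2$. This is excluded, as $F$ is
non-split.
\end{proof}

\begin{prop}\label{prop:small}
Let $F$ be a non-split decomposable form. For every $A>0$ there is a $\delta>0$
such that, for almost all $t$, there is no sporadic pair $(t,x)$ with
$|x|\leq T^A$ and $|F(t;x)|\leq T^\delta$.
\end{prop}
\begin{proof}
We show that, in a given good cube and a given class, only
$O_\epsilon(L^{r-1}T^\epsilon)$ parameters carry a sporadic solution. Summing
over the classes then gives $O(L^{r-1/2})$ parameters in each good cube, which
suffices by Lemma \ref{lem:good}.

A set of points that lies on no hypersurface of degree at most $a$ contains $M$
points with the same property. If there is no admissible vector, Lemma
\ref{lem:interp} thus places all parameters of the class on such a
hypersurface, and we conclude by Lemma \ref{lem:sz}.

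Otherwise, divide an admissible vector by the greatest common divisor of its
entries. We obtain $P\in\Z[s]^k$ with coprime entries and $\|P\|\ll T^{A+1}$.
By Lemma \ref{lem:unique}, every admissible vector is of the form $gP$ with
$g\in\Q[s]$. Consider the solutions $(\tau+s,x)$ in the class for which $x$ is
not a rational multiple of $P(s)$. Their parameters lie on a hypersurface of
degree at most $a$, for otherwise Lemma \ref{lem:interp} would give
$cx=g(s)P(s)$ with $c\neq0$ for one of them. There are $O(L^{r-1})$ such
parameters.

The other solutions have $x=cP(s)$, $c\in\Q^*$. Let $B(s)=F(\tau+s;P(s))$. If
$B$ is constant, none of them is sporadic. Suppose that $B$ is not constant. As
the entries of $P$ are coprime, there is an $i$ such that $B$ does not divide
$mP_i^n$ in $\Q[s]$. But $m=c^nB(s)$ at each of our solutions, and so
$mP_i(s)^n/B(s)=x_i^n$ is an integer. By Lemma \ref{lem:div}, this happens for
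$O_\epsilon(L^{r-1}T^\epsilon)$ values of $s$.
\end{proof}

\section{Large solutions}\label{sec:large}
\subsection{Triangles and heights}
In this section, $F$ is a connected decomposable form and $C_0>0$ is given. A
\emph{solution} is now a pair $(t,x)\in\cB(T)\times\Z^k$ with
$0<|F(t;x)|\leq T^{C_0}$. Constants depend only on $F$, $C_0$ and the weights.

For each triangle $\{\ell_{j_1},\ell_{j_2},\ell_{j_3}\}$, fix non-zero
$\gamma_1,\gamma_2,\gamma_3\in R$ with $\sum_i\gamma_i\ell_{j_i}=0$. Fix in the
same way a linear relation between any two proportional factors, and a non-zero
$k\times k$ minor of the coefficient matrix of the $\ell_j$. We discard those
$t$ at which $\Delta$, or the norm of one of these finitely many elements of
$R$, vanishes. Almost all $t$ remain. For them, the image of each of these
elements under each $\sigma$ has modulus between $T^{-C}$ and $T^C$.

Given a solution and a triangle, we define algebraic integers
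$u_i^\sigma=\sigma(\gamma_i\ell_{j_i}(x))$. The product of the integers
$(\Nm\ell_j(x))(t)$, $1\leq j\leq n$, is $(q(t)F(t;x))^N$. Hence
\begin{equation}\label{eq:triple}
u_1^\sigma+u_2^\sigma+u_3^\sigma=0,\qquad
1\leq\prod_\sigma|u_i^\sigma|\leq T^C .
\end{equation}
We let
\[h(u)=\sum_\sigma\log\max_i|u_i^\sigma| .\]

\begin{lem}\label{lem:tri}
For every solution there is a triangle with $\log|x|\ll h(u)+\log T$.
\end{lem}
\begin{proof}
By (\ref{eq:triple}), for any $i$, $i'$ and $\sigma$,
\[\frac{|u_i^\sigma|}{|u_{i'}^\sigma|}\leq
\prod_{\sigma'}\frac{\max_l|u_l^{\sigma'}|}{|u_{i'}^{\sigma'}|}\leq e^{h(u)}.\]
Let $h$ be the largest value of $h(u)$ over all triangles, and fix $\sigma$.
Since $F$ is connected, the ratio of any two of the $|\sigma(\ell_j(x))|$ is at
most $e^{Ch}T^C$. Their product is at most $T^C$, so each of them is at most
$e^{Ch}T^C$. Apply Cramer's rule.
\end{proof}

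We need one result from the theory of linear forms in logarithms. Let
$\mathfrak{h}$ be the absolute logarithmic height, and let $\kk$ be a number
field with discriminant $D_\kk$ and regulator $\Reg$. If $v_1,v_2,v_3$ are
non-zero integers of $\kk$ with sum zero, and their norms are at most $Y\geq2$
in modulus, then
\begin{equation}\label{eq:baker}
\mathfrak{h}(v_2/v_1)\ll|D_\kk|^3\log Y,
\end{equation}
where the implied constant depends only on $[\kk:\Q]$. Indeed, one can write
$v_i=v_i'\varepsilon_i$ with $\varepsilon_i$ a unit and
$\mathfrak{h}(v_i')\ll\log Y+\Reg$. The bound of Gy\H{o}ry and Yu for
$\sum_iv_i'\varepsilon_i=0$ is
\[\mathfrak{h}(\varepsilon_2/\varepsilon_1)\ll
\Reg\cdot\log(2+\Reg)\cdot\max(1,\mathfrak{h}(v_1'),\mathfrak{h}(v_2'),
\mathfrak{h}(v_3')),\]
and $\Reg\ll|D_\kk|$ by Landau's estimate. See \cite{GY}, or \cite{EG}, Ch.~1
and Ch.~4.

\begin{lem}\label{lem:baker}
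\textup{(i)} Every solution satisfies $\log|x|\leq T^C$.

\textup{(ii)} Let $\kk_0\subset\C$ be a fixed number field. If
$u_2^\sigma/u_1^\sigma\in\kk_0$ for every $\sigma$, then
$h(u)\ll_{\kk_0}\log T$.
\end{lem}
\begin{proof}
By (\ref{eq:triple}),
$h(u)\ll\log T+\max_\sigma\mathfrak{h}(u_2^\sigma/u_1^\sigma)$. The
discriminant of $\Q(\sigma(z))$ divides $(\Disc\Phi)(t)$. Thus (i) follows from
(\ref{eq:baker}) and Lemma \ref{lem:tri}. For (ii), let
$n_i=\prod_\sigma u_i^\sigma\in\Z$. The numbers $v_i=n_1u_i^\sigma/u_1^\sigma$
are integers of $\kk_0$ with sum zero, and $v_i$ divides $n_1n_i$. Apply
(\ref{eq:baker}) in $\kk_0$.
\end{proof}

Now fix a good cube, and consider the solutions with $t$ in the cube and
$|x|>T^A$. The constant $A$ will be chosen last, and no other constant depends
on it. For such a solution, let $H$ be the power of two with
$H\leq\log|x|<2H$. Since $H>\frac12A\log T$, any term $O(\log T)$ is as small a
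multiple of $H$ as we wish. By Lemma \ref{lem:tri} and (\ref{eq:triple}), there
are a constant $0<\lambda\leq1$ and a triangle such that
\begin{equation}\label{eq:scale}
h(u)\geq20N\lambda H,\qquad\bigl|\log|u_i^\sigma|\bigr|\leq CH .
\end{equation}
Let $\mu_\sigma$ and $\nu_\sigma$ be $\log\min_i|u_i^\sigma|$ and
$\log\max_i|u_i^\sigma|$, rounded up to multiples of $\lambda H$. Let
$i(\sigma)$ be the least index at which the minimum is attained.

We put two solutions in the same \emph{class} if they have the same $H$, the
same triangle, and the same $\mu_\sigma$, $\nu_\sigma$, $i(\sigma)$ for every
branch $\sigma$. By Lemma \ref{lem:baker}(i) and (\ref{eq:scale}), there are
$O(\log T)$ classes.

Of three complex numbers with sum zero, the two largest differ in modulus by a
factor of at most $2$. Hence (\ref{eq:triple}) gives
$\sum_\sigma(\mu_\sigma+2\nu_\sigma)\leq4N\lambda H$. As
$\sum_\sigma\nu_\sigma\geq h(u)$, we obtain
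\begin{equation}\label{eq:gain}
\sum_\sigma(\mu_\sigma+\nu_\sigma)\leq-16N\lambda H .
\end{equation}

\subsection{An auxiliary function}
\begin{lem}\label{lem:aux}
Let $\kappa$ be small enough and $A$ large enough. Then, for every class, there
are $\phi,\psi\in R$, not both zero and of degree $O(H/\log T)$, with the
following property. For every solution in the class and every $\sigma$, the
function
\[\Lambda^\sigma(s)=\phi^\sigma(s)u_1^\sigma+\psi^\sigma(s)u_2^\sigma\]
satisfies $|\Lambda^\sigma(s)|\leq2e^{-\lambda H}$ on $D(2L)$.
\end{lem}
\begin{proof}
Let $(g_\sigma,g_\sigma')$ be $(\phi^\sigma,\psi^\sigma)$,
$(\psi^\sigma,\phi^\sigma)$ or $(-\psi^\sigma,\phi^\sigma-\psi^\sigma)$
according as $i(\sigma)$ is $1$, $2$ or $3$. In each case
$\Lambda^\sigma=g_\sigma u_{i(\sigma)}^\sigma+g_\sigma'u_{i'}^\sigma$ for some
$i'$. To each of these $2N$ functions $g$ we attach a number $Y_g$, namely
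$e^{-\mu_\sigma-\lambda H}$ for $g_\sigma$ and $e^{-\nu_\sigma-\lambda H}$ for
$g_\sigma'$. It is enough to ensure that $|g|\leq Y_g$ on $D(2L)$ for every
$g$.

Let $a$ be a positive integer and $M=\binom{a+r}{r}$. We take $\phi$ and $\psi$
to be linear combinations of the $s^\alpha z^l$ with $|\alpha|\leq a$,
$0\leq l<N$, at first with real coefficients. Let $\cK\subset\R^{2NM}$ be the
convex symmetric set of coefficient vectors for which
\[|g_\alpha|\leq\tfrac12Y_ge^{-\lambda H}\qquad
\text{for all $g$ and all $|\alpha|\leq a$.}\]
These Taylor coefficients are $2NM$ linear forms on $\R^{2NM}$. Complex
conjugation permutes the branches and preserves $\mu_\sigma$, $\nu_\sigma$ and
$i(\sigma)$. Thus it permutes the linear forms and preserves their bounds. If
the $\alpha$ are ordered by degree, the matrix of the forms is block
triangular, with $M$ diagonal blocks, each of determinant
$\pm(\Disc\Phi)(\tau)$. By (\ref{eq:gain}),
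\begin{equation}\label{eq:vol}
\operatorname{vol}\cK\geq
\left(\frac{\prod_g\frac12Y_ge^{-\lambda H}}{|(\Disc\Phi)(\tau)|}\right)^M
\geq\bigl(e^{12N\lambda H}T^{-C}\bigr)^M\geq e^{\lambda HM}.
\end{equation}

The coordinates of $\phi$ in the basis $(z^l)$ are obtained from the
$\phi^\sigma$ by applying the inverse of the Vandermonde matrix
$(z^\sigma(s)^l)$, and likewise for $\psi$. By Lemma \ref{lem:good}, the
entries of this matrix and of its inverse are holomorphic and at most $T^C$ on
$D(T^{1/3})$. We apply the first inequality in (\ref{eq:taylor}) to them. It
follows that there is a constant $C_1\geq2$, \emph{independent of $a$}, such
that on $\cK$ all coefficients of $\phi$ and $\psi$, and all Taylor
coefficients of every $g$, are at most $e^{C_1H}$. By (\ref{eq:scale}) we may
also assume that $Y_ge^{-\lambda H}\geq e^{-C_1H}$.

Let $J$ be a positive integer with $10NC_1((1+1/J)^r-1)<\lambda$, and set
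\[b=\lceil21C_1H/\log T\rceil,\qquad a=Jb .\]
Some translate $y+\cK$ contains at least $\operatorname{vol}\cK$ integer
points. Subtract $y$ from each of them, and consider the values of the forms
$g_\alpha$ with $a<|\alpha|\leq a+b$. There are at most $2NM((1+1/J)^r-1)$ such
forms. Their values lie in a disc of radius $e^{C_1H}$, which can be covered by
at most $e^{5C_1H}$ sets of diameter at most $e^{-C_1H}$. By (\ref{eq:vol}) and
the choice of $J$, two of the integer points give values in the same set for
every one of these forms. Their difference yields $\phi,\psi\in R$, not both
zero, with coefficients at most $2e^{C_1H}$, such that
\[|g_\alpha|\leq Y_ge^{-\lambda H}\qquad
\text{for all $g$ and all $|\alpha|\leq a+b$.}\]

Since $a+b\ll H/\log T$, we can choose $\kappa$ so small that
\[\sum_{|\alpha|\leq a+b}(2L)^{|\alpha|}\leq2^r(4L)^{a+b}\leq e^{\lambda H/2}.\]
The Taylor polynomial of $g$ of degree $a+b$ is then at most $Y_g/2$ on
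$D(2L)$. To bound the remainder, write $g$ as a combination of the functions
$s^\alpha z^\sigma(s)^l$, $|\alpha|\leq a$, and apply (\ref{eq:taylor}) to
$z^\sigma(s)^l$ with $a+b-|\alpha|\geq b$ in place of $b$. On $D(2L)$ the
remainder is at most
\[e^{C_1H}e^{\lambda H/2}T^{C-b/7}\leq T^Ce^{(\lambda/2-2C_1)H}\leq Y_g/2 .\]
This proves the lemma.
\end{proof}

Write $\partial_i$ for the derivation $\partial/\partial t_i$ of $K$.

\begin{lem}\label{lem:vanish}
There is a constant $\epsilon_0>0$ such that the following holds with
$\omega=\lfloor\epsilon_0H/\log T\rfloor$. For every solution $(t,x)$ in the
class and every $\sigma$, the corresponding function $\Lambda^\sigma$ vanishes
to order greater than $\omega$ at $s=t-\tau$.
\end{lem}
\begin{proof}
We have $\partial_iz=-\Phi_{t_i}(z)/\Phi_Z(z)$, and $\Phi_Z(z)$ divides
$\Delta$ in $R$. Hence $\Delta\,\partial_iR\subset R$. From
\[\partial_i(\Delta^{-j}y)=
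\Delta^{-j-1}(\Delta\,\partial_iy-jy\,\partial_i\Delta)\]
we get, by induction, $\Delta^{|\beta|}\partial^\beta R\subset R$ for every
multi-index $\beta$. Thus
\[y_\beta=(\Delta^{|\beta|}\partial^\beta\phi)\,\gamma_1\ell_{j_1}(x)+
(\Delta^{|\beta|}\partial^\beta\psi)\,\gamma_2\ell_{j_2}(x)\]
lies in $R$. Its images under the homomorphisms at $t$ are
\[\sigma(y_\beta)=\Delta(t)^{|\beta|}(\partial^\beta\Lambda^\sigma)(t-\tau).\]

Let $|\beta|\leq\omega$. By Lemma \ref{lem:baker}(i), $|\beta|\leq T^C$, and so
$\beta!\leq T^{C|\beta|}$. Cauchy's inequality on the polydisc of radius $1$
around $t-\tau$ gives
\[|\sigma(y_\beta)|\leq2T^{C\omega}e^{-\lambda H}<1\]
for every $\sigma$, if $\epsilon_0$ is small enough. The $\sigma(y_\beta)$ form
a set of algebraic integers stable under $\mathrm{Gal}(\Qbar/\Q)$. Hence they
are all zero.
\end{proof}

\subsection{Wronskians}
\begin{prop}\label{prop:large}
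Let $F$ be a connected decomposable form. For every $C_0>0$ there is an $A>0$
such that, for almost all $t$, every $x\in\Z^k$ with $0<|F(t;x)|\leq T^{C_0}$
satisfies $|x|\leq T^A$.
\end{prop}
\begin{proof}
Fix a good cube and a class, and take $\phi$, $\psi$ and $\omega$ as above. For
$A$ large we have $\omega\gg H/\log T$. We will find a non-zero $W\in R$ of
degree $O(H/\log T)$ such that, for every solution $(t,x)$ in the class, some
$W^\sigma$ vanishes to order at least $\omega$ at $t-\tau$.

Suppose first that $W=\Delta(\phi\,\partial_i\psi-\psi\,\partial_i\phi)$ is
non-zero for some $i$. Since $u_1^\sigma\neq0$ and
\[u_1^\sigma W^\sigma=
\Delta(\Lambda^\sigma\partial_i\psi^\sigma-\psi^\sigma\partial_i\Lambda^\sigma),\]
this $W$ has the required property by Lemma \ref{lem:vanish}. If $\psi=0$, we
can take $W=\phi$.

In the remaining case, $\psi\neq0$ and $\rho=\phi/\psi$ is killed by every
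$\partial_i$. Then $\rho$ lies in the algebraic closure of $\Q$ in $K$. Hence
the $\rho^\sigma$ are constants in a number field $\kk_0$ that depends only on
$K$, and
\[\Lambda^\sigma=(\rho^\sigma u_1^\sigma+u_2^\sigma)\,\psi^\sigma .\]
If the first factor vanished for every $\sigma$, Lemma \ref{lem:baker}(ii)
would give $h(u)\ll\log T$. For $A$ large, this contradicts (\ref{eq:scale}).
So we can take $W=\psi$.

In all cases, $\Nm W=\prod_\sigma W^\sigma$ is a non-zero polynomial of degree
$O(\omega)$ that vanishes to order at least $\omega$ at every parameter of the
class. By Lemma \ref{lem:sz}, there are $O(L^{r-1})$ such parameters. Summing
over the classes, we find that $O(L^{r-1}\log T)$ points of each good cube
carry a solution with $|x|>T^A$. We conclude by Lemma \ref{lem:good}.
\end{proof}

\section{Thue equations and power integral bases}\label{sec:main}
\subsection{Specialization}
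We now put the two ranges together.

\begin{thm}\label{thm:main}
Let $F\in\Z[t][x_1,\dotsc,x_k]$ be a connected, non-split decomposable form.
There is a $\delta>0$ such that the following holds for all but
$O(T^{-\delta}\#\cB(T))$ elements $t$ of $\cB(T)$. Every $x\in\Z^k$ with
$0<|F(t;x)|\leq T^\delta$ is the value at $t$ of a polynomial solution.
\end{thm}
\begin{proof}
Apply Proposition \ref{prop:large} with $C_0=1$, and then Proposition
\ref{prop:small} with the resulting $A$.
\end{proof}

For binary forms no irreducibility is needed.

\begin{thm}\label{thm:thue}
Let $F\in\Z[t][x,y]$ be a binary form with at least three pairwise
non-proportional linear factors over the algebraic closure of $\Q(t)$, and let
$m$ be a non-zero integer. There is a $\delta>0$ such that the following holds
for all but $O(T^{-\delta}\#\cB(T))$ elements $t$ of $\cB(T)$. Every integer
solution of $F(t;x,y)=m$ is the value at $t$ of some $P\in\Q[t]^2$ satisfying
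$F(t;P(t))=m$ identically.
\end{thm}
\begin{proof}
The form $F$ is connected. By Theorem \ref{thm:main}, we may assume that it
splits over $\Qbar(t)$. By Gauss's lemma we can then write
$qF=\ell_1\dotsm\ell_n$, where $q$ is a non-zero rational integer and the
$\ell_j$ have coefficients in $\cO_\kk[t]$ for a fixed number field $\kk$. We
may assume that $\ell_1$ and $\ell_2$ are not proportional.

By Proposition \ref{prop:large}, we need only consider solutions of size at
most $T^A$. The numbers $v_j=\ell_j(t;x,y)$ divide $qm$ in $\cO_\kk$, and all
their conjugates are at most $T^C$. By Dirichlet's unit theorem, there are
$O((\log T)^C)$ possibilities for $(v_1,v_2)$. Fix one of them. The system
$\ell_1(P)=v_1$, $\ell_2(P)=v_2$ has a unique solution $P=E/B$ in $\kk(t)^2$.
Here $B\in\Z[t]$ is the norm of the determinant of $\ell_1,\ell_2$, and
$E\in\cO_\kk[t]^2$ has bounded degree and coefficients at most $T^C$. We have
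$(x,y)=P(t)$ whenever $B(t)\neq0$.

If $E\notin\Z[t]^2$, or if $F(t;P(t))$ is not identically $m$, then the
parameters $t$ in question lie on a hypersurface of bounded degree. Otherwise,
either $P$ is a polynomial solution, or Lemma \ref{lem:div}, applied to cubes
of side $\lfloor T\rfloor$, shows that $P(t)\in\Z^2$ for only a proportion
$O(T^{-1/2})$ of all $t$. We finish by summing over $(v_1,v_2)$.
\end{proof}

\begin{cor}\label{cor:schinzel}
Let $F$ and $m$ be as in Theorem \ref{thm:thue}. Suppose that $F(t;x,y)=m$ is
soluble in integers for every $t\in\Z^r$, or merely for a set of $t$ of
positive upper density. Then it is soluble in $\Q[t]$.\qed
\end{cor}

\subsection{Index forms}
Let $d\geq3$ and $f=a_0X^d+a_1X^{d-1}+\dotsb+a_d$. We consider two families. In
the \emph{general} family, $t=(a_0,\dotsc,a_d)$ and $|a_i|\leq T$. In the
\emph{monic} family, $a_0=1$, $t=(a_1,\dotsc,a_d)$ and
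$\hgt(f)=\max_i|a_i|^{1/i}\leq T$. In both, almost all $f$ are irreducible of
degree $d$, by the large sieve \cite{Ga}. We consider only such $f$.

Let $\theta$ be a root of $f$, and let $\cO_f$ be the ring of integers of
$\Q(\theta)$. Put
\[\zeta_i(X)=a_0X^i+\dotsb+a_{i-1}X,\qquad
\beta_x(X)=\sum_{i=1}^{d-1}x_i\zeta_i(X).\]
The elements $1,\zeta_1(\theta),\dotsc,\zeta_{d-1}(\theta)$ form a basis of an
order $R_f$ of discriminant $\Disc f$, whose structure constants are integer
polynomials in $t$ (\cite{BM}, \cite{Na}). If $f$ is monic, then
$R_f=\Z[\theta]$. The \emph{index form} $I(t;x)\in\Z[t][x]$ is the determinant
of $1,\beta_x(\theta),\dotsc,\beta_x(\theta)^{d-1}$ in this basis. Comparing
discriminants, we see that
\begin{equation}\label{eq:index}
I(t;x)=\pm a_0^{1-d}\prod_{i<j}
\frac{\beta_x(\theta_i)-\beta_x(\theta_j)}{\theta_i-\theta_j},
\end{equation}
where $\theta_1,\dotsc,\theta_d$ are the roots of the generic polynomial of the
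family.

\begin{lem}\label{lem:polsol}
In both families, $I$ is a connected, non-split decomposable form. In the
general family it has no polynomial solutions. In the monic family, its
polynomial solutions are the vectors $(c,0,\dotsc,0)$, $c\in\Q^*$.
\end{lem}
\begin{proof}
The map $x\mapsto(\beta_x(\theta_i))_i$ is a linear isomorphism onto
$d$-dimensional space modulo the line spanned by $(1,\dotsc,1)$. Hence the
factors in (\ref{eq:index}) are pairwise non-proportional and have no common
zero other than $0$. Any three indices give a triangle, and so $I$ is
connected. The Galois group of $f$ over $\Qbar(t)$ is $S_d$, which permutes the
factors transitively. Thus $I$ is irreducible over $\Qbar(t)$.

In the general family, (\ref{eq:index}) shows that $I$ is homogeneous in $t$ of
degree $(d-1)(d-2)/2>0$. Hence $I(t;P(t))$ vanishes at $t=0$ for every
$P\in\Q[t]^{d-1}$.

In the monic family, let $P$ be a polynomial solution. For $x=P(t)$, every
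factor in (\ref{eq:index}) lies in the polynomial ring
$\Q[\theta_1,\dotsc,\theta_d]$. Their product is a non-zero constant, so each
factor is constant. By symmetry they all equal the same $c$. Then
$\beta_P(X)-cX$ takes the same value at all $d$ roots. It has degree less than
$d$ and no constant term, and so it is zero. The converse is clear.
\end{proof}

To pass from $R_f$ to $\cO_f$, we use two results of Bhargava, Shankar and
Wang.
\begin{enumerate}
\item In both families, for almost all $f$, there is no square-free integer
$e>T^{1/2}$ such that $e^2\mid\Disc f$. This follows from the tail estimates in
\cite{BSW1}, Thm.~1.5, and \cite{BSW2}, Thm.~5. (They treat separately the
primes whose squares divide $\Disc f$ strongly and weakly; one of the two
corresponding factors of $e$ exceeds $T^{1/4}$.)
\item The monic $f$ with $\Z[\theta]=\cO_f$ have density $1/\zeta(2)$ when
ordered by $\hgt(f)$ (\cite{BSW1}, Thm.~1.2).
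\end{enumerate}

\begin{lem}\label{lem:smallindex}
Let $0<\eta\leq1$. In both families, $[\cO_f:R_f]\leq T^\eta$ for almost all
$f$.
\end{lem}
\begin{proof}
Let $g=[\cO_f:R_f]$, so that $g^2\mid\Disc f$. The discriminant is a primitive,
square-free polynomial in $t$. Its singular zeros modulo $p$ therefore number
$O(p^{r-2})$, and it vanishes on a proportion $O(p^{-2})$ of the residue
classes modulo $p^2$. By Lemma \ref{lem:sublevel}, there is also a constant
$0<c\leq1$ such that, for every $e$, it vanishes on a proportion
$O_\epsilon(e^{-c+\epsilon})$ of the classes modulo $e$. Let $\eta'=c\eta/4$.

The proportion of $f$ with $T^{\eta'}<\rad(g)\leq T^{1/2}$ is
$\ll\sum_{e>T^{\eta'}}e^{-3/2}$. Together with (1), this shows that
$\rad(g)\leq T^{\eta'}$ for almost all $f$. If moreover $g>T^\eta$, then $g$
has a divisor $e$ with $T^{\eta-\eta'}<e\leq T^\eta$ and
$\rad(e)\leq T^{\eta'}$. There are $O_\epsilon(T^{\eta'+\epsilon})$ such
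integers $e$. The proportion of $f$ concerned is thus
$O_\epsilon(T^{\eta'-c(\eta-\eta')+\epsilon})$, and
$\eta'-c(\eta-\eta')\leq-c\eta/2$.
\end{proof}

\begin{thm}\label{thm:mono}
Let $d\geq3$. There is an $\eta>0$ such that the following hold.

\textup{(i)} For almost all $f$ in the general family, there is no
$\gamma\in\cO_f$ with $[\cO_f:\Z[\gamma]]\leq T^\eta$. In particular,
$\Q(\theta)$ has no power integral basis.

\textup{(ii)} For almost all monic $f$, every $\gamma\in\cO_f$ with
$[\cO_f:\Z[\gamma]]\leq T^\eta$ lies in $\Q\theta+\Q$, and
$\Z[\gamma]=\Z[\theta]$ only if $\gamma\in\pm\theta+\Z$.
\end{thm}
\begin{proof}
Let $\delta\leq1$ be given by Theorem \ref{thm:main} for $I$, and let
$\eta=\delta/\binom d2$. By Lemma \ref{lem:smallindex}, we may assume that
$g=[\cO_f:R_f]\leq T^\eta$. Suppose $[\cO_f:\Z[\gamma]]\leq T^\eta$. Since
$g\gamma\in R_f$, we have $g\gamma\in\beta_x(\theta)+\Z$ for some
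$x\in\Z^{d-1}$, and
\[0<|I(t;x)|=[R_f:\Z[g\gamma]]=g^{\binom d2-1}[\cO_f:\Z[\gamma]]\leq T^\delta .\]
By Theorem \ref{thm:main} and Lemma \ref{lem:polsol}, this is impossible for
almost all $f$ in the general family, and it forces $\gamma\in\Q\theta+\Q$ for
almost all monic $f$. Finally, if $\Z[\gamma]=\Z[\theta]$, then $\Z[\gamma]$
has index $g\leq T^\eta$. Hence $\gamma=u\theta+v$ with $u,v\in\Q$, and the
equality of the two rings gives $u=\pm1$, $v\in\Z$.
\end{proof}

\begin{cor}\label{cor:density}
Let $d\geq3$, and order the monic integer polynomials of degree $d$ by
$\hgt(f)$. Those for which $\Q(\theta)$ has a power integral basis have density
\[\varpi_d=\zeta\bigl(\tfrac{d(d+1)}2-1\bigr)\big/\zeta(2).\]
For almost all $f$, a generator $\gamma$ of the ring $\cO_f$, if it exists, is
unique up to $\gamma\mapsto\pm\gamma+v$, $v\in\Z$.
\end{cor}
\begin{proof}
By Theorem \ref{thm:mono}, we need only consider generators
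$\gamma\in\Q\theta+\Q$. As $\theta\in\Z[\gamma]$, we then have
$\theta=u\gamma+v$ with $u,v\in\Z$. After changing the sign of $\gamma$ and
translating it, we may assume that $0\leq v<u$. Now $u$ is determined by
$[\cO_f:\Z[\theta]]=u^{\binom d2}$, and $v$ by $\theta-v\in u\cO_f$. This
proves uniqueness.

The $f$ that correspond to a given pair $(u,v)$ are exactly the polynomials
$u^df_1((X-v)/u)$, where $f_1$ is monic and irreducible and $\Z[X]/(f_1)$ is
maximal. We have $\hgt(f)=u\hgt(f_1)+O(u)$. Let $w=d(d+1)/2$. By (2), the
number of such $f$ with $\hgt(f)\leq T$ is asymptotic to
$u^{-w}\zeta(2)^{-1}\#\cB(T)$ for fixed $(u,v)$. It is $O(u^{-w}\#\cB(T))$
uniformly for $u\leq T$, and we may ignore $u>T$ by Lemma
\ref{lem:smallindex}. Summing over $v$ and $u$, we obtain the density
$\zeta(2)^{-1}\sum_{u\geq1}u^{1-w}$.
\end{proof}

\section{Earlier results and remaining questions}\label{sec:past}
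Thomas \cite{Th} conjectured that certain one-parameter families have no
sporadic solutions for large $t$, and many cases have been proved by linear
forms in logarithms; see \cite{He} and \cite{Le}. The specialization theorems
closest to ours are those of Amoroso, Masser and Zannier (\cite{AMZ1},
\cite{AMZ2}), who have also obtained polynomial bounds for solutions
\cite{AMZ3}. These results concern pencils that satisfy conditions on the units
of the function field. Where they apply, they cover all large $t$, which is
more than is true in general. The problem addressed in Corollary
\ref{cor:schinzel} goes back to the work of Davenport, Lewis and Schinzel on
conics \cite{DLS}, and was pursued for other curves in \cite{Sch}.

The second row of the first table in the introduction is due to Akhtari and
Bhargava \cite{AB}. For the same family, Faye \cite{Fa} showed that almost no
form of degree $n$ has a solution of size at most $(T/\log T)^n$. That family
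has no polynomial solutions, as one sees by setting $t=0$, and so Theorem
\ref{thm:thue} includes the density-zero statement conjectured in \cite{AB}.

The third row is due to Diao \cite{Di}, who gives explicit and uniform bounds.
In qualitative form it is the case $F=x^2-ty^2$ of Proposition
\ref{prop:small}. Diao uses Heath-Brown's approximate version \cite{HB} of the
determinant method of Bombieri and Pila \cite{BP}. The idea of placing all
solutions from a short range on one auxiliary variety by means of Taylor
expansions comes from that method. An auxiliary function linear in the
solution, followed by a Wronskian, is Thue's device \cite{Thu}; a version for
pencils is used in \cite{AMZ1}.

Gy\H{o}ry \cite{Gy} proved that an order has finitely many power bases up to
equivalence, and Evertse and Gy\H{o}ry bounded their number in terms of the
degree. See \cite{BEG} for these results, and for orders with several power
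bases in a fixed field. Alp\"oge, Bhargava and Shnidman \cite{ABS} showed that
a positive proportion of cubic fields have no power integral basis despite
having no local obstruction to one. The lower bound $1/\zeta(2)$ for the
density in Corollary \ref{cor:density} is the theorem of \cite{BSW1} quoted
above. Our statements on fields refer to the ordering by the height of a
defining polynomial, and not to the ordering by discriminant.

We have not tried to compute $\delta$; the value that the proof gives is small.
If $m$ is replaced by a polynomial $m(t)$, Proposition \ref{prop:large} still
bounds the solutions by a power of $T$ for almost all $t$. However,
(\ref{eq:prodU}) fails, and we do not know whether Theorem \ref{thm:thue}
remains true. Schinzel's problem for such equations, and for general pencils of
curves, is not settled here.

\appendix
\section{Zeros, small values and divisors of polynomials}
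The first lemma is the Schwartz--Zippel lemma with multiplicities; see
\cite{DKSS}.

\begin{lem}\label{lem:sz}
Let $P\in\C[s_1,\dotsc,s_r]$ be non-zero. The sum of the orders of vanishing of
$P$ at the points of $\{0,\dotsc,L-1\}^r$ is at most $L^{r-1}\deg P$.
\end{lem}

\begin{lem}\label{lem:sublevel}
Let $P$ be a polynomial of degree at most $e$ in $r$ variables over $\R$
(resp.\ $\Q_p$) having a coefficient of absolute value at least $1$. The set of
$u$ in $[-2,2]^r$ (resp.\ $\Z_p^r$) with $|P(u)|\leq\epsilon$ has measure
$O(\epsilon^c)$, where $c>0$ and the implied constant depend only on $e$ and
$r$.
\end{lem}
\begin{proof}
If $r=1$, factorization gives $|P(u)|\gg\prod|u-\xi|$, the product being over
the roots $\xi$ with $|\xi|\leq4$ (resp.\ $|\xi|\leq1$). Thus, for small
$\epsilon$, the point $u$ lies within $O(\epsilon^{1/e})$ of a root. If $r>1$,
write $P$ as a polynomial in $u_1$. One of its coefficients,
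$P_0(u_2,\dotsc,u_r)$, satisfies the hypothesis. Where
$|P_0|\leq\epsilon^{1/2}$, we use induction on $r$. Elsewhere we apply the case
$r=1$ to $P/P_0$.
\end{proof}

\begin{lem}\label{lem:div}
Let $B,E\in\Z[s_1,\dotsc,s_r]$ have bounded degree, with
$\|B\|,\|E\|,L\leq T^C$. Suppose that $B$ is non-zero and does not divide $E$
in $\Q[s]$. Then $B(s)\mid E(s)$ for only $O_\epsilon(L^{r-1}T^\epsilon)$
points $s\in\{0,\dotsc,L-1\}^r$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:sz}, we may discard the zeros of $B$. We may then cancel the
greatest common divisor of $B$ and $E$; by Gelfond's inequality, the
coefficients remain $O(T^C)$. Now $B$ involves some variable, say $s_1$. The
resultant $\Omega\in\Z[s_2,\dotsc,s_r]$ of $B$ and $E$ with respect to $s_1$ is
non-zero, and it lies in the ideal $(B,E)$ of $\Z[s]$. Discard the
$O(L^{r-1})$ points at which $\Omega$, or the leading coefficient of $B$ in
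$s_1$, vanishes. For each remaining $(s_2,\dotsc,s_r)$, the value $B(s)$ must
be one of the $O_\epsilon(T^\epsilon)$ divisors of $\Omega(s_2,\dotsc,s_r)$.
Each divisor arises from boundedly many $s_1$.
\end{proof}

\end{document}
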